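\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[No Phase Transition for One-Sided Ising Chains]{Absence of Phase Transition for One-Sided Long-Range Ising Chains with Exponent Close to One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the one-sided long-range Ising chain, i.e. the logit autoregression with coefficients
proportional to $n^{-\alpha}$, has a unique stationary law at every temperature when $\alpha>1$ is close enough to $1$.
The two-sided model has a phase transition for these exponents, and the variations of the transition
kernel are far from square summable.
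\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the stationary laws of a standard binary process with infinite memory,
the one-sided long-range Ising chain. We treat very slowly decaying couplings, where a phase transition would seem
most likely, and show that there is none.

Fix $\alpha>1$ and $\beta>0$, and put $w_n=n^{-\alpha}/\zeta(\alpha)$, $\phi(y)=\tanh(\beta y)$ and $\psi=(1+\phi)/2$.
The chain takes values in $\{-1,1\}$ and obeys
\begin{equation}\label{model}
\Pp(x_t=1\mid x_s,\,s<t)=\psi(Y_t),\qquad Y_t=\sum_{n\geq1}w_nx_{t-n}.
\end{equation}
Dividing by $\zeta(\alpha)$ only rescales the inverse temperature $\beta$. A stationary law satisfying \eqref{model}
is called a $g$-measure, and one speaks of a phase transition if there is more than one.

We recall what is known. Dyson \cite{Dyson} proved that the two-sided model has a phase transition for $1<\alpha<2$.
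So do Gibbs measures on the half-line, see Johansson, \"Oberg and Pollicott \cite{JOP2}; these are different objects
from solutions of \eqref{model}. Positive continuous kernels with several $g$-measures were constructed by
Bramson and Kalikow \cite{BK} and by Berger, Hoffman and Sidoravicius \cite{BHS}. Hulse \cite{Hulse2} gave an example
built on the logit model with specially chosen couplings.

The $n$-th variation of the kernel \eqref{model} has order $n^{1-\alpha}$. Uniqueness for $\alpha>2$ thus goes back to
Doeblin and Fortet \cite{DF}, and for $\alpha>3/2$ it follows from the square summability criterion of
Johansson and \"Oberg \cite{JO}. The improvements in \cite{JOP1} and in Berger, Conache, Johansson and \"Oberg \cite{BCJO}
stop at variations of order $n^{-1/2}$. Uniqueness for $\beta<1$ follows from the Dobrushin-type criterion of
Fern\'andez and Maillard \cite{FM}. See Gallo and Takahashi \cite{GT} for a discussion of this model.

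None of these criteria applies when $\alpha<3/2$ and $\beta\geq1$. There is also a real obstruction.
Gallesco, Gallo and Takahashi \cite{GGT} proved that dynamic uniqueness fails for $\alpha\leq3/2$,
so the chain does not forget its past in total variation. To our knowledge, whether there is a phase transition
was open for every $\alpha<3/2$. Our main result answers this near $\alpha=1$.

\begin{theorem}\label{main}
There is $\alpha_0>1$ such that, for every $1<\alpha<\alpha_0$ and every $\beta>0$, the chain \eqref{model}
has exactly one stationary law.
\end{theorem}

We do not estimate $\alpha_0$, and the range $\alpha_0\leq\alpha\leq3/2$ is not settled here.

We use the following conventions.
\begin{itemize}
\item We write $\alpha=1+\gamma$ and take $\gamma$ below a small absolute constant. The letters $c,C$ denote
positive absolute constants. With $H(n)=\sum_{k>n}w_k$ we have, for $n\geq1$,
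\begin{equation}\label{tail}
\tfrac12\gamma n^{-1-\gamma}\leq w_n\leq\gamma n^{-1-\gamma},\quad \tfrac12n^{-\gamma}\leq H(n)\leq n^{-\gamma},
\quad 1-H(n)\leq\gamma(1+\log n).
\end{equation}
\item The past at time $t$ is $z=(z_i)_{i\geq0}$ with $z_i=x_{t-i}$, and $\Pp_z$ is the law of the chain with past $z$ at time $0$.
We write $\Pp_+$ for the all-plus past.
\item The chain is driven by independent uniform variables: $x_t=1$ if $U_t\leq\psi(Y_t)$.
Copies driven by the same variables stay ordered. For copies $x\geq x'$ we put $D_t=(x_t-x'_t)/2$,
and call $t$ a disagreement if $D_t=1$.
\end{itemize}
Starting from the all-plus and all-minus pasts at a time tending to $-\infty$ gives a jointly stationary ergodic pair
$X\geq X'$ of solutions, between which every stationary solution lies \cite{Hulse1}.
Uniqueness is therefore equivalent to $m_+:=\E X_0=\E D_0=0$.

The idea of the proof is as follows. Either a renormalized mean-field equation has only the zero solution,
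or the chain moves between two metastable wells, staying in each for a time of some very large order $\tau$.
Two copies in opposite wells leave behind a field of order $H(\tau)\approx\tau^{-\gamma}$. An entropy argument shows that
the switching rate is far too insensitive for such a field to keep the copies apart.

In Section \ref{twowells} we deduce uniqueness from the existence of two wells. The wells are constructed in
Section \ref{construction}, using response estimates that are proved in Section \ref{response}.
Theorem \ref{main} has the following consequences.

\begin{theorem}
Let $1<\alpha<\alpha_0$ and $\beta>0$. From any past, the shifted chain converges in law to the stationary law,
which is a finitary coding of an i.i.d. sequence with countable alphabet. For every $\delta>0$,
\begin{equation}
\limsup_{t\to\infty}\frac1t\log\sup_z\Pp_z\left(|x_1+\cdots+x_t|>\delta t\right)<0.
\end{equation}
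\end{theorem}

\begin{proof}
Convergence follows by comparison with the two extreme pasts. By \cite[Theorem 1]{GT}, the unique stationary law of a
positive, continuous and attractive kernel is a finitary coding. Since $\E_+x_t\to0$, we can choose $\ell$ with
$\E_+(x_1+\cdots+x_\ell)\leq\delta\ell/2$. The sums over successive blocks of length $\ell$ are dominated by independent copies
of this sum under $\Pp_+$. Hoeffding's inequality and symmetry finish the proof.
\end{proof}

\section{Uniqueness from Two Wells}\label{twowells}

From now on $\beta\geq1$. Given an integer $L\geq1$, block $j$ is the time interval $(jL,(j+1)L]$, and $Z_j$ is the past at time $jL$.
For two ordered copies, with $t$ running over block $j$, define
\begin{equation}
\cD_j=\sum_tD_t,\qquad\cI_j=\sum_t\sum_{s<t}w_{t-s}D_s,\qquad J_j=\sum_t\sum_{s\leq jL}w_{t-s}D_s.
\end{equation}
Then $J_j\leq\cI_j\leq L$, and $J_{j+1}\leq J_j+\cD_j$ because $w$ is decreasing.

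We say that the chain \emph{has two wells} if there are integers $L$ and $\Lambda\geq\max(L,\beta,e^{1/\gamma})$,
and a nonempty increasing set $G$ of pasts, depending only on the last $\Lambda$ spins and disjoint from $-G$,
such that the following hold with $\varepsilon=\Lambda^{-1/\gamma^4}$.
\begin{itemize}
\item[(W1)] From every past, with probability at least $0.9$, $Z_j\in G\cup(-G)$ for some $1\leq j\leq\Lambda$.
\item[(W2)] $\Pp_z(Z_1\notin G)\leq\varepsilon$ for $z\in G$.
\item[(W3)] There are $0\leq\vartheta\leq\Lambda$ and $\ell_1\leq L$ such that, with $\Theta_j=\vartheta\sum_{0\leq i<\ell_1}D_{jL-i}$,
two copies started from ordered pasts in $G$ satisfy
\[
\E\cD_0\leq(1-1/\Lambda)\,\E\cI_0+\Theta_0-\E\Theta_1.
\]
\end{itemize}
By symmetry the same holds in $-G$. The sets $G$ and $-G$ are the wells.
An \emph{exit} is an index $j$ such that $Z_j$ is in a well and $Z_{j+1}$ is not in that well.
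A \emph{flip} is an index $j$ such that $Z_j$ is in a well and the previous visit to a well was to the other one.

The first lemma does not need the wells. Likelihood ratio comparisons of two pasts, as in part (ii), are standard;
see \cite{JOP1}, and \cite{Zhu} for nonlinear Hawkes processes.

\begin{lemma}\label{compare}
(i) For two ordered copies with given pasts and an event $\cE$ determined by one of them,
\[
\Pp(\cE,\ \cD_0+\cdots+\cD_{k-1}>0)\leq4\beta kJ_0\,\Pp(\cE).
\]
(ii) Let $f_t$, $1\leq t\leq T$, be the difference of the contributions of two pasts $z,z'$ to $Y_t$.
If $\cE$ depends only on $x_1,\dots,x_T$ and $q>1$, then
\[
\Pp_z(\cE)\leq e^{2\beta\|f\|_1}\Pp_{z'}(\cE),\qquad\Pp_z(\cE)\leq e^{q\beta^2\|f\|_2^2/2}\,\Pp_{z'}(\cE)^{1-1/q}.
\]
\end{lemma}

\begin{proof}
Both $\log\psi$ and $\log(1-\psi)$ are $2\beta$-Lipschitz. If there is no disagreement in $[1,t)$, the probability of one at $t$ is
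therefore at most $4\beta a_t\min(\psi(Y_t),1-\psi(Y'_t))$, where $a_t=\sum_{s\leq0}w_{t-s}D_s$.
Hence $\cE$ occurs with first disagreement at $t$ with probability at most $4\beta a_t\Pp(\cE)$. Summing over $t$ gives (i).
The Lipschitz bound also gives the first inequality in (ii). Since $(\log\cosh)''\leq1$, the conditional $q$-th moment of the
likelihood ratio of step $t$ is at most $\exp(q(q-1)\beta^2f_t^2/2)$. Now apply H\"older's inequality.
\end{proof}

In the rest of this section the chain has two wells.

\begin{lemma}\label{outside}
Let $k\leq1/\varepsilon$, and let $O$ be the number of $0\leq j<k$ with $Z_j$ in neither well. Then $\E_ze^{O/\Lambda}\leq C$ for every $z$.
\end{lemma}

\begin{proof}
By (W1), the length $\ell$ of an excursion outside the wells satisfies $\E e^{\ell/\Lambda}\leq\sum_{i\geq1}e^i10^{1-i}\leq4$.
By (W2), the expectation in the lemma is at most $4(1+3\varepsilon)^k$.
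\end{proof}

Set
\begin{equation}
B=4\Lambda^2,\qquad k_0=\lceil\Lambda^{20/\gamma}\rceil,\qquad n=\lceil k_0^{1/\gamma}\rceil\leq\Lambda^{21/\gamma^2},
\qquad r=\Pp_+(Z_n\in-G).
\end{equation}
Each spin takes either value with conditional probability at least $e^{-3\beta}$, and $\Lambda$ minus spins lead into $-G$.
Together with (W2), this gives
\begin{equation}\label{rbounds}
e^{-B}\leq r\leq n\varepsilon.
\end{equation}
The next lemma says that, after a delay, no past makes a flip much more likely than the all-plus past does.
Its proof converts relative entropy into disagreements, as in Marton \cite{Marton}.

\begin{lemma}\label{harnack}
Let $\cE=\{Z_j\notin-G\text{ for }0\leq j<n,\ Z_n\in-G\}$. Then $\Pp_z(\cE)\leq Cr$ for every $z$.
\end{lemma}

\begin{proof}
We may assume $p:=\Pp_z(\cE)\geq r$. The law $Q=\Pp_z(\cdot\mid\cE)$ has relative entropy at most $B$ with respect to $\Pp_z$.
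By the entropy inequality and Lemma \ref{outside}, the $Q$-expected number of $j<n$ with $Z_j\notin G$ is at most $C\Lambda^3$.

We build three processes block by block: $x$ with law $Q$, and $x^+,\hat x$ starting from the all-plus past.
In each block, fresh uniform variables produce a candidate continuation of $x$ under \eqref{model}.
Couple it maximally with the true continuation under $Q$. The process $x^+$ follows the uniform variables, so it has law $\Pp_+$.
The process $\hat x$ follows them if the coupling succeeds, and is all plus in this block otherwise.
Thus $\hat x\geq x$ and $\hat x\geq x^+$. By the chain rule and Pinsker's inequality, the expected number of failures in any $k$ blocks is
at most $\sqrt{kB}$.

Let $D=(\hat x-x)/2$, $d(u)=\E D_{nL-u}$ and $A(k)=\sum_{0\leq u<kL}d(u)$. Sum (W3) over the last $k\leq n$ blocks.
A failure, or a block with $Z_j\notin G$, costs at most $C\Lambda^2$. Since $\sum w_s=1$, we get
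\begin{equation}\label{Ak}
A(k)\leq\Lambda\sum_{u\geq kL}d(u)\big(H(u-kL)-H(u)\big)+C\Lambda^6\sqrt k.
\end{equation}
Let $k\leq n/4$ and average \eqref{Ak} over the indices $k'\in[k,2k)$. The averaged coefficient of $d(u)$ in the sum is at most
$Ck^{-\gamma}$ for $u<4kL$. It is at most $C2^{-s}(2^sk)^{-\gamma}$ for $2^{s-1}kL\leq u<2^skL$, $s\geq3$. Since $A$ is increasing,
\begin{equation}
A(k)\leq C\Lambda\Sigma(k)+C\Lambda^6\sqrt k,\qquad\Sigma(k):=\sum_{s\geq2}2^{-s}(2^sk)^{-\gamma}A(2^sk).
\end{equation}
Let $S$ be the maximum of $A(k)/(\sqrt k+kn^{-\gamma})$ over $k_0\leq k\leq n/4$. Using $A(k)\leq kL$ beyond $n/4$, we find in this range
\[
\Sigma(k)\leq C\gamma^{-1}\big(k^{-\gamma}S(\sqrt k+kn^{-\gamma})+Lkn^{-\gamma}\big).
\]
As $\gamma^{-1}\leq\Lambda$ and $k_0^{-\gamma}\leq\Lambda^{-20}$, it follows that $S\leq C\Lambda^6$.
Then $k_0^{-1/2}\Sigma(k_0)\leq C\Lambda^{-13}$, because $n^{-\gamma}\leq1/k_0$.

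Let $f$ be the difference of the fields that $\hat Z_{n-k}$ and $Z_{n-k}$ produce during the last $k$ blocks. Then
\[
\|f\|_2\leq2\sum_{i\geq0}D_{(n-k)L-i}\Big(\sum_{a=1}^{kL}w_{a+i}^2\Big)^{1/2}.
\]
The same averaging shows that the mean of $\E\|f\|_2$ over $k\in[k_0,2k_0)$ is at most $Ck_0^{-1/2}\Sigma(k_0)$.
So we can fix $k$ in this range such that $\beta^2B\|f\|_2^2\leq1$ with probability at least $3/4$.

The function $V(z')=\Pp_{z'}(Z_k\in-G)$ is decreasing, and its defining event does not involve the past $z'$, since $kL\geq\Lambda$.
By the Markov property, $Q(V(Z_{n-k})<p/4)\leq1/4$. Lemma \ref{compare}(ii) with $q=B$ now shows that, with probability at least $1/2$,
\[
V(\hat Z_{n-k})\geq(p/7)^{B/(B-1)}\geq cp,
\]
where we used $p\geq e^{-B}$. Hence $r=\E V(Z^+_{n-k})\geq\E V(\hat Z_{n-k})\geq cp$.
\end{proof}

\begin{lemma}\label{flips}
For every past and every $j\geq(B+1)n$, the probability of a flip at $j$ is at most $CBnr$.
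\end{lemma}

\begin{proof}
Call a flip fresh if its well was not visited at the previous $n$ indices. By Lemma \ref{harnack}, a fresh flip at a given index $j'\geq n$
has probability at most $Cr$. A flip at $j'$ that is not fresh is preceded by another flip in $(j'-n,j')$.
So a flip at $j$ forces a fresh flip, or else $B$ exits, in $(j-Bn,j]$. The latter has probability at most $(Bn\varepsilon)^B\leq e^{-B}\leq r$.
\end{proof}

\begin{theorem}[Two Wells]\label{wellsunique}
If the chain has two wells, then $m_+=0$.
\end{theorem}

\begin{proof}
We work with the stationary pair $X\geq X'$. Block $j$ is \emph{good} if $Z_j$ and $Z'_j$ lie in the same well, and \emph{bad} otherwise.
From any state, the block $n$ steps later is good with probability at least $r$, since $Z_j\in-G$ implies $Z'_j\in-G$.
So runs of bad blocks are finite, and the conditional expected wait for a good block is at most $n/r$.

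If a maximal run of bad blocks contains a disagreement, the part from the first block with a disagreement to the end of the run
is an \emph{episode}. Put $k=\Lambda^4$, and call an episode \emph{long} if it has more than $k$ blocks.
A bad block is \emph{quiet} if the earlier blocks of its run have no disagreement.
Let $\mathsf n$ and $\mathsf n'$ be the probabilities that an episode, respectively a long episode, starts at block $0$. Let
\[
\mathsf i=\E[\cI_0;\,0\text{ good}],\qquad\mathsf d=\E[\cD_0;\,0\text{ good}],\qquad\mathsf q=\E[J_0;\,0\text{ quiet}].
\]

\emph{Step 1.} By (W3) and stationarity,
\[
\mathsf d\leq(1-1/\Lambda)\mathsf i+\E[\Theta_1;\,0\text{ bad},\,1\text{ good}]\leq(1-1/\Lambda)\mathsf i+\Lambda^2\mathsf n.
\]
Let a disagreement at $s$ send mass $w_{t-s}$ to each $t>s$. By stationarity, $\mathsf i$ is the expected mass sent from block $0$ to good blocks.
Good blocks contribute at most $\mathsf d$. An episode of $\ell$ blocks sends at most $\sum_{i<\ell L}H(i)\leq CL\ell^{1-\gamma}$ beyond its end.
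By Jensen's inequality, $\mathsf i-\mathsf d\leq CL(k\mathsf n+(n/r)^{1-\gamma}\mathsf n')$. Therefore
\begin{equation}\label{step1}
\mathsf i\leq C\Lambda^6\mathsf n+C\Lambda^2(n/r)^{1-\gamma}\mathsf n'.
\end{equation}

\emph{Step 2.} Along the quiet blocks of a run, $J_j$ does not increase. After $\Lambda$ blocks without disagreement,
a block is good as soon as one copy is in a well. So by (W1), a run has at most $C\Lambda$ quiet blocks in conditional expectation.
A good block is followed by a bad one only if a copy exits. Hence (W2) and Lemma \ref{compare}(i) give
\begin{equation}\label{step2}
\mathsf q\leq C\Lambda\,\E[J_0+\cD_0;\,0\text{ good},\,1\text{ bad}]\leq C\Lambda^3\varepsilon\,\mathsf i,
\qquad\mathsf n\leq4\beta\mathsf q\leq C\Lambda^4\varepsilon\,\mathsf i.
\end{equation}

\emph{Step 3.} For each copy, let $\cE$ be the event that it flips in $[-k,k]$, or is outside the wells at more than $k/3$ indices of $[-k,k]$.
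By Lemmas \ref{outside} and \ref{flips}, $\cE$ has conditional probability at most $n^2r$ given $Z_{-n^2}$.

If a long episode starts at $0$, then $\cE$ occurs for one of the copies. Suppose not. Then each copy visits only one well in $[-k,k]$.
Both are in wells at some index of $[0,k]$, and that block is bad, so the wells are opposite.
Thus the blocks $-k,\dots,-1$ belong to the same bad run and contain no disagreement.
At some index of $[-k+\Lambda,0]$ the copies are then in opposite wells while agreeing on their last $\Lambda$ spins, which is impossible.

Let $\mathcal A$ be the event that block $-n^2$ is good, or quiet, or among the first $k+1$ blocks of an episode.
It is determined at the start of that block, and by \eqref{step2},
\[
\E[J_{-n^2};\mathcal A]\leq\mathsf i+\mathsf q+kL\mathsf n\leq2\mathsf i.
\]
By Lemma \ref{compare}(i), the event $\mathcal A$ contributes at most $C\beta n^4r\,\mathsf i$ to $\mathsf n'$.
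If $\mathcal A$ fails and an episode starts at $0$, then a long episode ends in $[-n^2,0)$ and a copy exits afterwards in this interval.
This has probability at most $n^2\mathsf n'\cdot2n^2\varepsilon\leq\mathsf n'/2$. Hence $\mathsf n'\leq n^5r\,\mathsf i$.

Combining the three steps with \eqref{rbounds},
\[
\mathsf i\leq C\big(\Lambda^{10}\varepsilon+\Lambda^2n^6(n\varepsilon)^\gamma\big)\mathsf i\leq\mathsf i/2,
\]
because $\varepsilon^\gamma=\Lambda^{-1/\gamma^3}$ and $n\leq\Lambda^{21/\gamma^2}$. So $\mathsf i=0$.
When block $0$ is good, the two pasts therefore coincide, and then $X=X'$. This has positive probability, and hence probability one by ergodicity.
\end{proof}

\section{Construction of the Wells}\label{construction}

Put $\beta_0=10^5$. Large $\beta$ can be treated directly.

\begin{lemma}\label{strong}
If $\beta\geq\beta_0$, the chain has two wells.
\end{lemma}

\begin{proof}
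Let $\eta_t$ be the indicator of $U_t>\psi(0.02)$, which has mean at most $e^{-0.04\beta}$, and let $\xi_t=\sum_{s=1}^{t-1}w_s\eta_{t-s}$.
If $Y_s\geq0.02$ for $1\leq s<t$, then $x_s=-1$ forces $\eta_s=1$. Since $w$ is decreasing,
\begin{equation}\label{Ylower}
Y_t\geq\max\big(Y_1,\,1-2H(t-1)\big)-2\xi_t.
\end{equation}
For $a\in\{0.01,0.2\}$ put $n_a=\lceil e^{a/(2\gamma)}\rceil$. The first $n_a$ weights sum to at most $2a/3$.
Chernoff's bound for the remaining terms, with parameter $0.02\beta/w_{n_a}$, gives
\begin{equation}\label{xitail}
\Pp(\xi_t>a)\leq\exp\big((1-0.02\beta a/3)/w_{n_a}\big)\leq\exp\big(-\beta e^{a/(2\gamma)}\big).
\end{equation}
Let $L$ be the least even integer with $H(L/2)\leq0.001$. Set
\[
G=\Big\{z:\sum_{i<L}w_{i+1}z_i\geq\tfrac12\Big\},\qquad n_0=\lceil e^{0.05/\gamma}\rceil\leq L/2,\qquad\Lambda=\lceil e^{4\beta n_0}\rceil.
\]
Start in $G$. If $\xi_t\leq0.2$ for $t\leq L+1$, then \eqref{Ylower} gives $Y_t\geq0.02$ throughout the block and $Z_1\in G$.
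The exceptional probability is at most $(L+1)\exp(-\beta e^{0.1/\gamma})\leq\varepsilon$. This proves (W2).

We have $\phi'\leq1/4$ on $[0.02,\infty)$. Apply Lemma \ref{compare}(i) to the event that the field of the lower copy falls below $0.02$
in the block. This gives $\E\cD_0\leq\frac14\E\cI_0+4\beta L\varepsilon J_0\leq\frac12\E\cI_0$, which is (W3) with $\vartheta=0$.

From any past, forcing $n_0$ plus spins or $n_0$ minus spins yields fields that differ by $2(1-H(n_0))>0.08$.
By symmetry we may suppose that the first choice gives a field of at least $0.04$.
Now \eqref{Ylower} and \eqref{xitail} with $a=0.01$ show that $Z_1\in G$ with conditional probability at least $1/2$.
Each block thus ends in a well with probability at least $\frac12e^{-3\beta n_0}$, and (W1) follows.
\end{proof}

For $1\leq\beta\leq\beta_0$ we need a renormalized version of $\phi$. Allow pasts with entries in $[-1,1]$, and write
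\[
m_q=\E_zx_q,\qquad y_q=\E_zY_q,\qquad\partial_i=\partial/\partial z_i.
\]
The following result is proved in Section \ref{response}.

\begin{theorem}[Response Estimates]\label{RG}
Let $1\leq\beta\leq\beta_0$. Either $m_+=0$, or there are an integer $L\geq e^{c/\gamma}$ and an odd smooth function
$\Phi:\mathbb R\to(-1,1)$ such that $\kappa:=\Phi'(0)-1\geq cL^{-\gamma}$,
\begin{equation}\label{shape}
c\leq\Phi'(y)\leq C,\qquad cy\leq-\Phi''(y)\leq Cy\qquad(0\leq y\leq2),
\end{equation}
and, for all pasts and $1\leq q\leq L$, with $e_q=m_q-\Phi(y_q)$,
\begin{gather}
0\leq\partial_im_q,\ \partial_iy_q\leq C\min(w_{i+1}q^\gamma,\gamma q^{\gamma-1})\qquad(i\geq0),\label{infl}\\
|m_{q+1}-m_q|+|y_{q+1}-y_q|\leq Cq^{\gamma-1},\label{slow}\\
|e_q|\leq Cq^{-1/5},\qquad|\partial_ie_q|\leq CL^{0.001}q^{-0.04}w_i\qquad(i\geq1).\label{err}
\end{gather}
\end{theorem}

Assume the second alternative until the proof of Theorem \ref{main}. Note that $L\to\infty$ as $\gamma\to0$, and $\gamma^{-1}\leq C\log L$. Put
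\[
\rho=L^{-1/8},\qquad\varepsilon_0=\exp(-L^{1/5}),\qquad N=\lceil L^{2/\gamma}\rceil,\qquad T=\lceil3N/\rho\rceil.
\]
Then $\rho=o(\kappa^2)$ and $H(N)\leq L^{-2}$. Let $\bar x_t$ and $\bar Y_t$ be the averages of $x$ and $Y$ over the
$\ell=\lfloor\sqrt L\rfloor$ times ending at $t$, so that $\bar Y_t=\sum_sw_s\bar x_{t-s}$.
Call $t$ \emph{calm} if $|\bar x_t-\Phi(\bar Y_t)|\leq\rho$.

\begin{lemma}\label{conc}
For every past and $L^{3/4}\leq q\leq L$, with probability at least $1-\varepsilon_0$, the time $q$ is calm,
$|\bar Y_q-y_q|\leq\rho$ and $|\bar x_q-\Phi(y_q)|\leq\rho$.
In particular, each time $t\geq L$ is calm with probability at least $1-\varepsilon_0$.
\end{lemma}

\begin{proof}
By \eqref{infl}, revealing $x_s$ changes the conditional means of $\bar x_q$ and $\bar Y_q$ by at most $C(\ell+q-s)^{\gamma-1}$.
The squares sum to at most $C\ell^{2\gamma-1}$. By \eqref{slow}, the means are within $CL^{\gamma-1/4}$ of $m_q$ and $y_q$.
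Azuma's inequality gives $|\bar x_q-m_q|+|\bar Y_q-y_q|\leq L^{-1/7}$ outside an event of probability $\varepsilon_0$. Now use \eqref{err}.
\end{proof}

Let $g(y)=\Phi(y)-y$. By \eqref{shape} and $g(1)<0$, it has a unique maximum on $[0,1]$, at a point $y_*$,
and $y_*\asymp\kappa^{1/2}$, $g(y_*)\asymp\kappa^{3/2}$. For a small absolute constant $\delta$ put
\[
u=(1-2\delta)y_*,\qquad u'=(1-\delta)y_*,\qquad v=(1+\delta)y_*.
\]
Then $g\geq(1-C\delta^2)g(y_*)$ on $[u,v]$. For some $\lambda=c\kappa\leq1/2$,
\begin{equation}\label{slopes}
\Phi'\geq1+2\lambda\ \text{ on }[-u',u'],\qquad\Phi'\leq1-2\lambda\ \text{ on }[v-2\rho,1].
\end{equation}

\begin{lemma}\label{determ}
(i) If $a\in[u,v]$, $\bar x_s\geq a$ for $t-N\leq s<t$, and $t$ is calm, then $\bar x_t\geq a+\rho$.

(ii) If $|\bar x_t|\geq\Phi(u')-\rho$ and all times in $[t-T,t']$ are calm, then, for one choice of sign, $\pm\bar x_s\geq v$ for all $s\in[t+T,t']$.
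\end{lemma}

\begin{proof}
(i) We have $\bar Y_t\geq a-\rho$, so $\bar x_t\geq a+g(a)-C\rho$.

(ii) Move backwards from $t$, by at most $N$ at a time, as long as this raises $|\bar x|$ by more than $\rho$.
We reach $t_0\geq t-N/\rho$ with $M:=|\bar x_{t_0}|\geq\Phi(u')-\rho$ and $|\bar x|\leq M+\rho$ on $[t_0-N,t_0]$.
Say $\bar x_{t_0}=M$, and put $a=\Phi(u)$. Then $1-a/M\geq c\delta$.

We show by induction that $\bar x\geq a$ on $[t_0,t']$. If this holds before $t_0+s$, then, with $h=H(s-1)$,
\[
\bar Y_{t_0+s}-u\geq g(u)+(M-a)h-F(s),\qquad F(s):=\sum_{i\geq1}w_{s+i}(M-\bar x_{t_0-i}).
\]
Clearly $F(s)\leq2Mh+3\rho$. Since $w$ is decreasing and $t_0$ is calm, also
\[
F(s)\leq F(0)+2\rho=M-\bar Y_{t_0}+2\rho\leq g(y_*)+3\rho.
\]
If $h\leq g(u)/(4M)$, the first bound gives $\bar Y_{t_0+s}-u\geq g(u)/2-3\rho$.
Otherwise the second gives $\bar Y_{t_0+s}-u\geq(1+c\delta)g(u)-g(y_*)-3\rho$.
For small $\delta$ both are at least $c\kappa^{3/2}$, so calmness yields $\bar x_{t_0+s}\geq a$.
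As $a\geq u$, applying (i) at most $1+1/\rho$ times finishes the proof.
\end{proof}

Define $\Theta_j$ as in (W3), with $\ell_1=L^{0.98}$ and $\vartheta=C_1L^\gamma$ for a large absolute constant $C_1$.

\begin{lemma}\label{block}
Consider two ordered pasts. If $\Phi'(y_q)\leq1-2\lambda$ for $L^{3/4}\leq q\leq L$ and all pasts on the segment between them, then
\begin{equation}\label{contract}
\E\cD_0\leq(1-\lambda)\E\cI_0+\Theta_0-\E\Theta_1.
\end{equation}
If instead $\Phi'(y_q)\geq1+2\lambda$ there, then
\begin{equation}\label{expand}
\E\cD_0\geq(1+\lambda)\E\cI_0-\Theta_0+\E\Theta_1.
\end{equation}
\end{lemma}

\begin{proof}
With sums over $1\leq q\leq L$, put
\[
\Delta_i=\vartheta\mathbf 1_{i<\ell_1}-\vartheta\sum_{q>L-\ell_1}\partial_im_q.
\]
By integration along the segment, it suffices to prove, for each $i$,
\[
\sum\partial_im_q\leq(1-\lambda)\sum\partial_iy_q+\Delta_i,\quad\text{respectively}\quad
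\sum\partial_im_q\geq(1+\lambda)\sum\partial_iy_q-\Delta_i.
\]
If $i<\ell_1$, then \eqref{infl} gives $\Delta_i\geq\vartheta/2$ and bounds both sums by $CL^\gamma$. So both inequalities hold.

If $i\geq\ell_1$, then $w_i\leq CL^{0.021}w_{L+i}$ and $\sum\partial_iy_q\geq Lw_{L+i}$.
Write $\partial_im_q=\Phi'(y_q)\partial_iy_q+\partial_ie_q$. By \eqref{infl} and \eqref{err},
the terms with $q<L^{3/4}$ contribute at most $CL^{0.75+\gamma}w_i$, we have $\sum|\partial_ie_q|\leq CL^{0.961}w_i$,
and $|\Delta_i|\leq CL^{0.98+3\gamma}w_{L+i}$. The total is at most $L^{-0.01}\sum\partial_iy_q\leq\lambda\sum\partial_iy_q$.
\end{proof}

\begin{lemma}\label{escape}
From every past, with probability at least $N^{-2}$, $|\bar x_t|\geq\Phi(u')-\rho$ for some $\ell\leq t\leq NL^2$.
\end{lemma}

\begin{proof}
Couple the chain with the copy whose past differs only in $z_L$. Let $\mathcal U$ be the set of pasts with $|y_q|\leq u'$ for $L^{3/4}\leq q\leq L$.
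Let $p$ be the probability that one of the copies has $Z_j\notin\mathcal U$ for some $j<NL$.
By monotonicity and \eqref{slopes}, inequality \eqref{expand} applies while both are in $\mathcal U$.
Put $I_j=\E(\cI_0+\cdots+\cI_{j-1})$, so that $L^{-2}\leq I_j\leq jL$ for $j\geq1$. Since $\Theta_0=0$, for $N\leq j\leq NL$ we get
\begin{align*}
\lambda I_j-CNL^3p&\leq\sum_{j'<j}\E(\cD_{j'}-\cI_{j'})\leq\sum_{t=1}^{jL}H(jL-t)\E D_t\\
&\leq\beta(I_j-I_{j-N})+\beta H(N)I_j.
\end{align*}
The last step uses $\E\cD_{j'}\leq\beta\E\cI_{j'}$. If $p\leq N^{-1}L^{-6}$, this gives $I_{j-N}\leq(1-\lambda/(2\beta))I_j$.
Then $L^{-2}\leq(1-\lambda/(2\beta))^{L-1}NL^2$, which is false.

So $p>N^{-1}L^{-6}$, and by Lemma \ref{conc} the event in the statement has probability at least $p/4$ for one of the copies.
By Lemma \ref{compare}(ii), its probabilities for the two copies differ by a factor of at most $e^{4\beta}$.
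\end{proof}

\begin{lemma}\label{moderate}
In the second alternative of Theorem \ref{RG}, the chain has two wells.
\end{lemma}

\begin{proof}
Let $\Lambda=N^5$ and $\varepsilon_1=(L\varepsilon_0)^{1/2}$. Then $\varepsilon\geq\exp(-C\log^6L)\geq3\varepsilon_1$. Put
\[
\pi(z)=\Pp_z(\bar x_t<v\text{ for some }-N\leq t\leq L).
\]
Let $G$ consist of the pasts that agree in their last $2N$ spins with some $z$ having $\pi(z)\leq\varepsilon_1$.
This set is increasing. By Lemma \ref{compare}(ii), $\pi\leq2\varepsilon_1$ on $G$. In particular $\bar x_0\geq v$ on $G$, so $G$ and $-G$ are disjoint.

Suppose that $\bar x\geq v$ on $[jL-N,jL]$, and that block $j$ contains a non-calm time with conditional probability at most $\varepsilon_1$.
Then $Z_j\in G$ by Lemma \ref{determ}(i). For $j\geq1$, the second condition fails with probability at most $\varepsilon_1$,
by Lemma \ref{conc} and Markov's inequality. Taking $j=1$ proves (W2).

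For (W1), wait for a time $T+L$, apply Lemma \ref{escape}, and wait until block $N^2$.
All times in $[L,N^2L]$ are calm, except with probability $N^2L\varepsilon_0$.
By Lemma \ref{determ}(ii) and the previous paragraph, $Z_{N^2}$ is in a well with probability at least $N^{-2}/2$.
Repeating this proves (W1). By symmetry it also shows that $G$ is nonempty.

From a past in $G$ we have $\bar Y_q\geq v-\rho$ for $1\leq q\leq L$ with probability at least $1/2$.
By Lemma \ref{conc}, $y_q\geq v-2\rho$ for $q\geq L^{3/4}$, and the same holds for all larger pasts.
Now \eqref{slopes} and \eqref{contract} give (W3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\beta<1$, then $m_+=\E D_0\leq\beta\sum_sw_s\E D_{-s}=\beta m_+$, so $m_+=0$.
If $\beta\geq1$, then by Lemma \ref{strong}, Theorem \ref{RG} and Lemma \ref{moderate}, either $m_+=0$ or the chain has two wells.
In the latter case Theorem \ref{wellsunique} applies.
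\end{proof}

\section{Response Estimates}\label{response}

It remains to prove Theorem \ref{RG}, so $1\leq\beta\leq\beta_0$. We enlarge the model to
\[
Y_t=b+h_t+\sum_{s\geq1}w_sx_{t-s},\qquad b\in\mathbb R,
\]
with a past $z$ having entries in $[-1,1]$. The variables $h_t$ serve only for differentiation and are then set to zero. Thus
$\partial_b=\sum_s\partial/\partial h_s$ and $\partial_i=\sum_sw_{s+i}\,\partial/\partial h_s$.
All bounds below are uniform in $(z,b)$, so they survive conditioning on the past.

For a finite set $\mathcal S$ of times, let $\E^{\mathcal S}$ denote expectation when the spins in $\mathcal S$ are replaced by
independent uniform variables on $[-1,1]$. Let $F$ be a smooth function of $Y_1,\dots,Y_t$.
Writing the difference between the outcomes $x_s=\pm1$ as the integral of a derivative gives
\begin{equation}\label{diff}
\frac{\partial}{\partial h_s}\E^{\mathcal S}F=\E^{\mathcal S}\frac{\partial F}{\partial Y_s}
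+\mathbf 1_{s\notin\mathcal S}\sum_{a>s}w_{a-s}\frac{\partial}{\partial h_a}\E^{\mathcal S\cup\{s\}}[\phi'(Y_s)F].
\end{equation}
Iterating, we obtain a random walk representation in the spirit of \cite{BFS}:
\begin{equation}\label{path}
\frac{\partial m_t}{\partial h_s}=\sum_{s=s_0<\cdots<s_p=t}\ \prod_{j=1}^pw_{s_j-s_{j-1}}\ \E^{\{s_0,\dots,s_p\}}\prod_{j=0}^p\phi'(Y_{s_j}).
\end{equation}
In particular $0\leq\partial m_t/\partial h_s\leq\beta\,\partial y_t/\partial h_s$.
Let $R(n)=\sup_{z,b}\partial m_{n+1}/\partial h_1$. Say that $\mathcal H(L,A)$ holds if, for all $z,b$ and $1\leq n\leq L$,
\begin{equation}\label{hyp}
\sum_{q\leq n}\frac{\partial m_q}{\partial h_1}\leq An^\gamma,\qquad\partial_bm_n\leq An^\gamma.
\end{equation}
In Lemmas \ref{pointwise}--\ref{improve} we assume that $L\geq2$ and that $\mathcal H(L,20\beta_0^2)$ holds. All times are at most $L$.
The first proof is a splitting argument of the type introduced by Simon \cite{Simon}.

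\begin{lemma}\label{pointwise}
We have $R(0)\leq\beta$ and $R(n)\leq C\gamma n^{\gamma-1}$ for $1\leq n<L$. Moreover, \eqref{infl} and \eqref{slow} hold.
\end{lemma}

\begin{proof}
Suppose that $R(j)\leq K\gamma j^{\gamma-1}$ for $1\leq j<n$. Label the sites of a path in \eqref{path} from $0$ to $n$, and split it at the step
$q\to a$ with $q<n/2\leq a$. If $a-q\geq n/4$, bound $w_{a-q}$ by $C\gamma n^{-1-\gamma}$.
Conditioning just before time $n/2$, the two bounds in \eqref{hyp} control the sums over $q$ and $a$.
These paths contribute at most $C\gamma n^{\gamma-1}$. Otherwise $q$ and $n-a$ exceed $n/4$, and the contribution is at most
\[
C(K\gamma n^{\gamma-1})^2\sum_{j\leq n}jw_j\leq CK^2\gamma^3n^{\gamma-1}.
\]
The induction closes for a suitable absolute $K$ and small $\gamma$.

Splitting at $s=q/2$ gives $\sum_sw_sR(q-s)\leq C\gamma q^{\gamma-1}$. Also $\partial_im_q\leq w_{i+1}\partial_bm_q$.
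Together with $\partial_iy_q=w_{q+i}+\sum_{s<q}w_{q-s}\partial_im_s$, this proves \eqref{infl}.
Finally, the pasts at times $0$ and $1$ produce fields that differ by at most $2w_s$ after $s$ steps.
So $|m_{q+1}-m_q|\leq2\sup\partial_0m_q$, and likewise for $y$.
\end{proof}

The next lemma plays the role of the tree graph bounds of Aizenman and Newman \cite{AN}.

\begin{lemma}\label{higher}
For $1\leq k\leq4$,
\[
\sum_{s_1,\dots,s_k}\Big|\frac{\partial^km_t}{\partial h_{s_1}\cdots\partial h_{s_k}}\Big|\leq Ct^{0.01},
\]
and the same holds for $y_t$.
\end{lemma}

\begin{proof}
The bound for $y$ follows from that for $m$. By \eqref{diff}, each new derivative creates an increasing path from $s_i$.
The path stops when it meets an earlier one, and differentiates the factor there.
Since $|\phi^{(j)}|\leq C\phi'$ for $j\leq4$, we must bound a sum over trees rooted at $t$, formed by increasing paths from the
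marked vertices $s_1,\dots,s_k$. A tree with vertex set $\mathcal S$ has weight $\prod w\cdot\E^{\mathcal S}\prod_{s\in\mathcal S}\phi'(Y_s)$.

Call a vertex special if it is marked or has several children. There are at most $7$ special vertices.
List all vertices in increasing order. Start a new \emph{run} at each special vertex, and at each vertex whose only child is not
its predecessor in the list. Runs occupy disjoint time intervals. By successive conditioning and \eqref{path},
summing over the interior of a run from $q$ to $a$ gives a factor of at most $R(a-q)$.

We now sum over the runs backwards from $t$. The state is the set $S$ of pending right endpoints, and $|S|\leq4$.
A move removes $a=\max S$, chooses the left endpoint $q$ of its run, and adds the children of $q$.
The moves with $q$ special have total weight at most $C\sum_{j<t}R(j)\leq Ct^\gamma$.
In any other move, $a'=\max(S\setminus\{a\})$ exists, $q>a'$, and the child $a''\notin S$ of $q$ is less than $a'$.
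With $p=a-a'$ and $d=a'-a''$, Lemma \ref{pointwise} bounds the weight of this move, summed over $q$, by
\[
\sum_{j<p}R(j)w_{p+d-j}\leq\frac{C\gamma}{p+d}\Big(\frac pd\Big)^\gamma.
\]
Put $\theta=1/5000$ and $\Psi(S)=\prod(t/|s-s'|)^\theta$, the product being over unordered pairs in $S$. Then $1\leq\Psi\leq t^{6\theta}$.
Let $S'$ be the new state and $j=p+d=a-a''$. The weighted sum of $\Psi(S')/\Psi(S)$ over non-special moves is at most
\[
C\gamma\sum_{j>p}\frac1j\Big(\frac pj\Big)^\theta\prod_{s\in S\setminus\{a\}}\Big(1+\frac j{|a''-s|}\Big)^{2\theta},
\]
where the sum omits $a''\in S$. By H\"older's inequality, the product has bounded average over each dyadic range of $j$.
So the sum is at most $C\gamma/\theta\leq1/2$. Consequently, the sequences of non-special moves from any state have total weight at most
$2t^{6\theta}$. The full sum is at most $(Ct^{6\theta+\gamma})^7\leq Ct^{0.01}$.
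\end{proof}

\begin{lemma}\label{localeq}
If $q,q'\geq n$ and $y_q(z,b)=y_{q'}(z',b')$, then $|m_q(z,b)-m_{q'}(z',b')|\leq Cn^{-1/5}$.
\end{lemma}

\begin{proof}
We may assume $n\geq4$. Put $k=\lfloor\sqrt n/2\rfloor$. Let $F(m,y)$ be the value of $m_k$ for the constant past $m$ and $b=y-m$.
The field that these produce at time $s$ is $y-m(1-H(s-1))$, so $F$ is decreasing in $m$. Hence it is enough to prove
\begin{equation}\label{fixedpt}
|m_q-F(m_q,y_q)|\leq Cn^{-1/5}.
\end{equation}
Condition at time $\tau=q-k$, and let $f_s$ be the contribution of $b$ and of the past at $\tau$ to $Y_{\tau+s}$.
By \eqref{infl}, revealing $x_{\tau-j}$ changes the conditional mean of $f_s$ by at most $C(s+j)^{\gamma-1}$.
So $f_s$ has variance at most $Cs^{2\gamma-1}$. By \eqref{slow},
\[
\E f_s=y_{\tau+s}-\sum_{j<s}w_jm_{\tau+s-j}=y_q-m_q(1-H(s-1))+O(kq^{\gamma-1}).
\]
Interpolating linearly between the two pairs $(z,b)$, we bound the left side of \eqref{fixedpt} by
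\[
C\sum_{s\leq k}R(k-s)\big(s^{\gamma-1/2}+kq^{\gamma-1}\big)\leq Cn^{-1/5}.\qedhere
\]
\end{proof}

Since $\partial_by_n\geq1$, the relation $\Phi_n(y_n(0,b))=m_n(0,b)$ defines an odd smooth function $\Phi_n:\mathbb R\to(-1,1)$.
Put $\Phi=\Phi_L$, $\kappa_L=\Phi'(0)-1$ and $e_q=m_q-\Phi(y_q)$.

\begin{lemma}\label{Phi}
For $n\leq L$ we have $\|\Phi_L-\Phi_n\|_{C^3}\leq Cn^{-0.02}$. The function $\Phi$ satisfies \eqref{shape} and $\Phi'\leq1+\kappa_L$ on $\mathbb R$. Moreover,
\begin{equation}\label{ebounds}
|e_q|\leq Cq^{-1/5},\qquad|\partial_be_q|\leq Cq^{-0.09},\qquad|\partial_ie_q|\leq Cq^{-0.04}/i\quad(i\geq1).
\end{equation}
\end{lemma}

\begin{proof}
For $n\leq n'\leq2n$, Lemma \ref{localeq} gives $\|\Phi_{n'}-\Phi_n\|_\infty\leq Cn^{-1/5}$.
Lemma \ref{higher} and the chain rule give $\|\Phi_n^{(4)}\|_\infty\leq Cn^{0.04}$.
The interpolation inequality $\|f^{(j)}\|_\infty\leq C\|f\|_\infty^{1-j/4}\|f^{(4)}\|_\infty^{j/4}$ and a dyadic sum prove the first claim.

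For fixed $n$, $\|\Phi_n-\phi\|_{C^3}\to0$ as $\gamma\to0$, uniformly in $\beta\leq\beta_0$.
So $\Phi$ is as close to $\phi$ in $C^3$ as we wish, uniformly in $L$.
Since $\Phi''(0)=0$, $\phi'''(0)<0$ and $\phi''<0$ on $(0,\infty)$, we get \eqref{shape} and $\Phi'\leq\Phi'(0)$.

The bound on $e_q$ is Lemma \ref{localeq}. Consider a segment of pairs $(z,b)$, parametrized by $[0,1]$, along which every field changes at rate at most $1$.
On it $|e_q''|\leq Cq^{0.02}$ by Lemma \ref{higher}. Taylor's formula with step $q^{-0.11}$ gives $|e_q'|\leq Cq^{-0.09}$ at the starting point.
This covers $\partial_be_q$. It also covers moving any set of nonnegative $z_i$ down, or any set of negative $z_i$ up.
Splitting the indices according to the signs of $z_i$ and $\partial_ie_q$, we get $\sum_i|\partial_ie_q|\leq Cq^{-0.09}$.

Hence some $i'\in[i,i(1+q^{-0.045})]$ has $|\partial_{i'}e_q|\leq Cq^{-0.045}/i$.
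Since $w_{s+i'}/w_{s+i}=1+O(q^{-0.045})$, we have
\[
|\partial_ie_q-\partial_{i'}e_q|\leq Cq^{-0.045}(\partial_im_q+\partial_iy_q).
\]
By \eqref{infl}, this is at most $Cq^{-0.04}/i$.
\end{proof}

\begin{lemma}\label{improve}
There is an absolute $c_0>0$ such that $\kappa_L(L^\gamma-1)\leq c_0$ implies $\mathcal H(L,10\beta_0)$.
\end{lemma}

\begin{proof}
Put $\kappa^+=\max(\kappa_L,0)$. By \eqref{tail}, for $1\leq k\leq K$ and $K\geq2$,
\begin{equation}\label{star}
(1-H(k))k^\gamma+\gamma(1+\log k)\leq C(K^\gamma-1).
\end{equation}
Let $a=\max_{s\leq n}\partial_by_s$. By Lemma \ref{Phi}, $\partial_bm_s\leq(1+\kappa^+)a+Cs^{-0.09}$ for $s\leq n$.
Since $\partial_by_t=1+\sum_{s<t}w_{t-s}\partial_bm_s$, we get
\[
a\leq1+(1-H(n))(1+\kappa^+)a+C\gamma.
\]
For small $c_0$, \eqref{star} gives $\kappa^+(1-H(n))\leq H(n)/2$. So $a\leq4/H(n)$ and $\partial_bm_n\leq8\beta n^\gamma$.

For the first bound in \eqref{hyp}, consider the influence of $z_i$ that is still to arrive after time $n$:
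\begin{equation}\label{mass}
\mu(i,n):=H(n+i)+\sum_{q\leq n}H(n-q)\partial_im_q=H(i)+\sum_{q\leq n}(\partial_im_q-\partial_iy_q).
\end{equation}
Let $\Gamma(j)\geq1$ be the supremum of $\mu(i,n)/H(i)$ over $i\geq j$, $0\leq n\leq L$ and $z,b$.
Lemma \ref{pointwise} gives $\sum_{s\leq n}R(s)H(n-s)\leq C$, so $\Gamma(0)\leq C$.
In particular $\sum_{q\leq k}\partial_im_q\leq Ck^\gamma H(i)$. Coupling two nearby pasts and conditioning at a time $k\leq n$ gives
\begin{equation}\label{markov}
\mu(i,n)\leq H(k+i)\Gamma(k+i)+\sum_{q\leq k}H(k-q)\Gamma(k-q)\partial_im_q.
\end{equation}

Let $j$ be large and $i\geq j$. Put $k=\min(n,\lfloor j^{1.02}\rfloor)$ and $K_j=\min(L,j^{1.02})$. By \eqref{star},
\[
\sum_{q\leq k}\partial_iy_q\leq\sum_{q\leq k}w_{q+i}+(1-H(k))\sum_{q\leq k}\partial_im_q\leq C(K_j^\gamma-1)H(i).
\]
By \eqref{ebounds}, $\sum_{q\leq k}|\partial_ie_q|\leq Ck^{0.96}/i\leq Cj^{-0.005}H(i)$. So \eqref{mass} gives
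\[
\mu(i,k)\leq(1+C\delta_j)H(i),\qquad\delta_j:=j^{-0.005}+\kappa^+(K_j^\gamma-1).
\]
If $j^{1.02}\geq L$, then $k=n$ and $\Gamma(j)\leq1+C\delta_j$.
If $k<n$, Lemma \ref{pointwise} gives $\partial_im_q\leq Ck^{\gamma-1}H(i)$ for $k/2\leq q\leq k$.
So the terms of \eqref{markov} with $k-q<j^{1.01}$ sum to at most $Cj^{-0.005}H(i)$. In all cases
\[
\Gamma(j)\leq(1+C\delta_j)\,\Gamma(j^{1.01}).
\]
Iterate this from a large absolute integer $j_0$ until $j^{1.02}\geq L$. By convexity, $K_j^\gamma-1\leq(L^\gamma-1)\log K_j/\log L$,
and the numbers $\log K_j$ sum to at most $C\log L$. So the $\delta_j$ sum to at most $Cj_0^{-0.005}+Cc_0$.
Hence $\Gamma(j_0)\leq2$ for suitable $j_0$ and $c_0$.

Finally, \eqref{markov} with $k=\min(n,j_0)$ and \eqref{infl} give $\mu(0,n)\leq2+C\gamma j_0\leq3$.
Thus $\sum_{q\leq n}\partial_0m_q\leq3/H(n)\leq6n^\gamma$. By \eqref{diff},
\[
\sum_{q\leq n}\frac{\partial m_q}{\partial h_1}\leq\beta(1+6n^\gamma)\leq10\beta_0n^\gamma.\qedhere
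\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{RG}]
Clearly $\mathcal H(1,10\beta_0)$ holds. Since $\partial m_L/\partial h_s\leq\beta\,\partial y_L/\partial h_s$,
the property $\mathcal H(L-1,10\beta_0)$ implies $\mathcal H(L,20\beta_0^2)$.
By Lemma \ref{improve}, the induction continues as long as $\kappa_L(L^\gamma-1)\leq c_0$.

Suppose it never stops. Then $\Phi_L$ converges in $C^3$ to a function $\Phi_\infty$ that satisfies \eqref{shape} and $\Phi_\infty'(0)\leq1$.
From the all-plus past, with $b=0$, both $m_q$ and $y_q$ tend to $m_+$. By \eqref{ebounds}, $m_+=\Phi_\infty(m_+)$, and strict concavity forces $m_+=0$.

Otherwise, let $L$ be the first integer with $\kappa_L(L^\gamma-1)>c_0$. Then $\kappa_L\geq c_0L^{-\gamma}$, and $L\geq e^{c/\gamma}$ since $\kappa_L\leq\beta_0$.
Lemmas \ref{pointwise} and \ref{Phi} apply at this $L$ and give everything except the last bound in \eqref{err}.
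For $i\leq L^2$ it follows from \eqref{ebounds}, because $1/i\leq C\gamma^{-1}L^{2\gamma}w_i$.
For $i>L^2$ we have $w_{s+i}=w_i(1+O(1/L))$ for $s\leq L$. Hence $|\partial_ie_q|\leq w_i|\partial_be_q|+Cw_iL^{\gamma-1}$, and \eqref{ebounds} applies again.
\end{proof}

\section{Concluding Remarks}

We have shown that, for $\alpha$ close to $1$, the one-sided chain has no phase transition at any temperature.
The mean-field picture survives only as metastability: when there are two wells, each is left at a tiny rate,
but the choice between them is eventually forgotten.

The two parts of the proof use different features of the couplings. In Section \ref{twowells} the decisive one is the polynomial decay of $H$,
which produces the factor $r^\gamma$ in the last inequality. Some condition on the couplings is needed, in view of \cite{BK,Hulse2}.
In Sections \ref{construction} and \ref{response} the decisive feature is that each single coupling is small.
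This keeps the renormalized function $\Phi$ concave on $[0,2]$, so that there is either one stable state or a pair of wells.

For $\alpha_0\leq\alpha\leq3/2$ we have no control of the shape of $\Phi$ at intermediate temperatures.
We expect uniqueness at all temperatures in this range too, but we have not proved it.

\end{document}
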